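\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\speci}{sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Gh}{Gh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Invariant cycles for singular models]{On the $p$-adic local invariant cycle theorem for singular models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
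Let $X$ be proper, flat and generically smooth over the ring of integers of a $p$-adic field. Wu proved that, for semistable $X$, the specialization map from the rigid cohomology of the special fibre to $D_{crys}$ of the \'etale cohomology of the generic fibre is bijective in slopes $[0,1)$, and he conjectured this for regular $X$. We prove it for singular $X$: we allow rational singularities, $+$-rational singularities (for instance all splinters, with no resolution assumed), and their finite quotients, tame or wild. For arbitrary $X$ we prove it in a sharp range of degrees, given by the depth of $X$ along the locus where the singularities are worse.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{} Throughout, $K$ is a finite extension of $\bq_p$ with ring of integers $R$, uniformizer $\pi$ and residue field $k$. We write $\eta$ and $s$ for the two points of $S=\Spec(R)$, $\bar\eta$ and $\bar s$ for geometric points above them, and $I$ for the inertia subgroup of $G=\Gal(\bar K/K)$. A {\em model} is a proper, flat $S$-scheme with smooth generic fibre. We call a model {\em semistable} if each connected component is strictly semistable over the ring of integers of a finite extension of $K$.

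For every model $X$, Wu \cite[Prop.~1.1]{wu} constructed a functorial $\phi$-equivariant map
\[ \speci': H^i_{rig}(X_s/k)\to D_{crys}(H^i(X_{\bar\eta},\bq_p)), \]
as predicted by Flach and Morin \cite{fm}. By Berthelot, Bloch and Esnault \cite[Thm.~1.1]{bbe}, the slope $[0,1)$-part of the source is Witt vector cohomology. So $\speci'$ restricts to a map
\begin{equation}\label{sp}
\speci': H^i(X_s,W\co_{X_s})_\bq\to D_{crys}(H^i(X_{\bar\eta},\bq_p))^{[0,1)}.
\end{equation}

\begin{theorem}[{\cite[Thm.~1.1 and \S3.2]{wu}}]\label{wuthm}
If $X$ is semistable, (\ref{sp}) is bijective.
\end{theorem}

Wu conjectured the same for regular $X$ \cite[Conj.~1.3]{wu}. He also made a conjecture for regular $X$ in all slopes \cite[Conj.~1.2]{wu}, which is closely tied to the monodromy weight conjecture. For regular $X$, Berthelot, Esnault and R\"ulling \cite{ber} had shown that the source of (\ref{sp}) vanishes if $H^i(X_\eta,\co)=0$. Binda, Gallauer and Vezzani \cite{bgv} later constructed a Clemens--Schmid complex, which is exact when the monodromy weight conjecture holds. Integral versions of the slope $0$ statement for smooth $X$ are due to Li--Liu \cite{ll} and Gabber--Li \cite{gl}.

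This paper is about singular $X$, where neither the trace map of \cite{ber} nor absolute purity is available. Over $\mathbb C$, the analogous statement for $\mathrm{Gr}^0_F$ holds if the total space has rational singularities \cite{kls}. In characteristic $p$ there is the related notion of Witt-rational singularities \cite{be}, \cite{cr}, and Baudin \cite{baudin} proved its slope $0$ version for $F$-rational singularities.

\subsection{} Let $(A,\fm)$ be a normal, Cohen--Macaulay local domain of dimension $a$, flat and essentially of finite type over $R$. Let $A^+$ be its integral closure in an algebraic closure of its fraction field. We consider two conditions on such a ring.
\begin{enumerate}
\item[(a)] $A$ is {\em $+$-rational}: $p\in\fm$, and $H^a_\fm(A)\to H^a_\fm(A^+)$ is injective.
\item[(b)] There is a proper birational $r:\tilde V\to\Spec(A)$ with $\tilde V$ regular, $r_*\omega_{\tilde V}=\omega_A$ and $R^1r_*\omega_{\tilde V}=0$.
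\end{enumerate}
If $p\in\fm$, condition (a) holds for all splinters, that is, rings which are direct summands of each of their finite extensions (these are Cohen--Macaulay by \cite{bhatt}). In particular it holds for regular rings \cite{andre} and their pure subrings. It also holds if $A/\pi$ is $F$-rational \cite[\S3]{ms}. Condition (b) holds for rational singularities, whose definition requires all $R^jr_*\omega_{\tilde V}$ with $j>0$ to vanish. For the vanishing of $R^1r_*\omega_{\tilde V}$ in the Cohen--Macaulay klt case see \cite{bkr}.

\begin{defi}\label{rattype}
An open subscheme $U$ of a model $X$ is {\em of rational type} if it is normal and has an \'etale covering by integral schemes $V$ with the following property. There is a finite surjective morphism $V'\to V$, with $V'$ integral, such that each local ring of $V'$ of residue characteristic $p$ is normal, Cohen--Macaulay and satisfies (a) or (b).

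Let $\Sigma\subseteq X_s$ be the complement of the largest open subscheme of rational type, and put
\[ c(X)=\inf_{x\in\Sigma}\depth\co_{X,x}\in\{1,2,\dots,\infty\}. \]
\end{defi}

The degree of $V'\to V$ may be divisible by $p$. Thus wild quotient singularities are of rational type, although they need not be Cohen--Macaulay. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be any model. The map (\ref{sp}) is bijective for $i\le c(X)-2$ and injective for $i=c(X)-1$. In particular, if $X$ is of rational type, then for all $i$
\[ H^i(X_s,W\co_{X_s})_\bq\simeq D_{crys}(H^i(X_{\bar\eta},\bq_p))^{[0,1)}. \]
\end{theorem}

Regular models are of rational type, so \cite[Conj.~1.3]{wu} is a special case. If $X$ is Cohen--Macaulay of relative dimension $n$, the theorem gives bijectivity for $i<n-\dim\Sigma$. The range of bijectivity is sharp, even for isolated log canonical hypersurface singularities (Example \ref{sharp}).

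\begin{cor}\label{cor}
Let $X$ be a model of rational type and $k'/k$ a finite extension.
\begin{enumerate}
\item $H^i(X_{\bar s},\bq_p)\simeq H^i(X_{\bar\eta},\bq_p)^I$ for all $i$.
\item The class of $|X_s(k')|$ modulo $|k'|$ depends only on $X_\eta$. It is $1$ if $X_\eta$ is geometrically connected and $H^i(X_\eta,\co)=0$ for all $i>0$.
\item For $i=0,1$ the map $\speci'$ is bijective in all slopes.
\end{enumerate}
\end{cor}

Part (2) extends the congruence of \cite{ber} to singular models. Apart from (3), we prove nothing in slopes $\ge1$. Remark \ref{open} says what else is left open.

The proof uses the Witt vectors of $X$ itself, and not only those of $X_s$. Their ghost components take values in the coherent cohomology of the generic fibre. This point of view comes from the formal groups of Artin--Mazur \cite{am} and Stienstra \cite{st}.

In section \ref{ghostsect} we show that ghost components detect the target of (\ref{sp}). As in \cite{ber}, the reason is weak admissibility. In section \ref{tracesect} we construct a trace map on Witt vector cohomology for alterations of schemes of rational type, using the coniveau spectral sequence and Bhatt's theorems on $A^+$. In section \ref{proofsect} we prove Theorem \ref{main}. The compatibility of trace maps singled out in \cite[\S1.2]{wu} then only has to be checked on ghost components, where it is automatic.

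\section{\bf Preliminaries on Witt vectors and construction of the ghost map}\label{ghostsect}

For a $\bz_p$-algebra $B$, let $W_m(B)$ be the ring of $p$-typical Witt vectors of length $m$. It has ghost components $w_j(x)=\sum_{l\le j}p^lx_l^{p^{j-l}}$ for $j<m$, and the Frobenius $F:W_{m+1}\to W_m$ satisfies $w_jF=w_{j+1}$. We make $W_m(B)$ a $\bz_p$-algebra through the map $\bz_p\to W(\bz_p)$ with constant ghost components. Then $F$, the $w_j$ and the maps in the exact sequence
\begin{equation}\label{dev}
0\to\co\xrightarrow{V^m}W_{m+1}\co\to W_m\co\to0
\end{equation}
are $\bz_p$-linear. For $Z$ of finite type over $S$ put
\[ M^i(Z)=\bigl(\varprojlim_m H^i(Z,W_m\co_Z)\bigr)\otimes\bq,\qquad \Gh^i(Z)=\prod_{j\ge0}H^i(Z_\eta,\co). \]
Thus $M^i(Z)$ is a $\bq_p[F]$-module, and there is a functorial map
\[ w=(w_j)_{j\geq 0}:M^i(Z)\to\Gh^i(Z),\qquad w_j=w_0F^j. \]

Let $\mathcal P$ be the set of monic polynomials in $\bz_p[T]$ all of whose roots have valuation in $[0,1)$, where $v(p)=1$. For a $\bq_p[F]$-module $M$, let $M^{[0,1)}$ be the union of the kernels of $P(F)$ for $P\in\mathcal P$. For a $\phi$-module over a finite unramified extension of $\bq_p$, with $F=\phi$, this is the usual slope $[0,1)$-part.

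\begin{lemma}\label{lift}
If $Z$ is proper and flat over $S$, then restriction is an isomorphism $M^i(Z)^{[0,1)}\simeq H^i(Z_s,W\co_{Z_s})_\bq$.
\end{lemma}

\begin{proof}
Put $J=p\co_Z$ and $Z_1=Z\otimes\bz/p$. The kernel of $W_m\co_{Z_1}\to W_m\co_{Z_s}$ is killed by a power of $p$ independent of $m$. Hence $D^i:=M^i(Z_1)$ equals $H^i(Z_s,W\co_{Z_s})_\bq$. By \cite[Thm.~1.1]{bbe} it is killed by $P(F)$ for some $P\in\mathcal P$.

Consider the exact sequences $0\to W_m(J)\to W_m\co_Z\to W_m\co_{Z_1}\to0$. By (\ref{dev}) all their cohomology groups are finitely generated $\bz_p$-modules. They are therefore compact, and the long exact sequences remain exact in the limit:
\[ D^{i-1}\to C^i\otimes\bq\to M^i(Z)\to D^i\to C^{i+1}\otimes\bq,\qquad C^i=\varprojlim_m H^i(Z,W_m(J)). \]
It suffices to show that $P(F)$ is bijective on $C^i\otimes\bq$ for all $i$ and all $P\in\mathcal P$. The connecting maps then vanish, and the snake lemma for $P(F)$ gives the result.

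We use the logarithmic coordinates of Zink \cite{zink}. Since $\co_Z$ has no $p$-torsion, for $x\in W_m(J)$ we can form
\[ p^{-j}w_j(x)=x_j+\sum_{l<j}p^{l-j}x_l^{p^{j-l}}. \]
Each term lies in $J$, because $p^r-r\ge1$. These additive maps are triangular in the $x_j$, so they define an isomorphism $W_m(J)\simeq J^m$. Hence $C^i=\prod_{j\ge0}H^i(Z,J)$, with $F=p\sigma$ for the shift operator $\sigma$. If $\lambda$ runs through the roots of $P$, then
\[ P(pT)=P(0)Q(T),\qquad Q(T)=\prod_\lambda(1-pT/\lambda)\in1+p\bz_p[T]. \]
Finally, $Q(\sigma)$ is invertible on the $p$-adically complete module $C^i$.
\end{proof}

From now on we regard (\ref{sp}) as a map
\[ \speci':M^i(X)^{[0,1)}\to\mathcal D^i(X):=D_{crys}(H^i(X_{\bar\eta},\bq_p))^{[0,1)}. \]

\subsection{The semistable case}

\begin{lemma}\label{faithful}
If $Z$ is a semistable model, then $w$ is injective on $M^i(Z)^{[0,1)}$.
\end{lemma}

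\begin{proof}
We may assume that $Z$ is strictly semistable over $\co_L$, with $L/K$ finite. Let $\varpi$ be a uniformizer of $L$, let $k_L$ be the residue field, and put $L_0=W(k_L)[1/p]$. Let $\mathcal S$ be the $p$-adically completed divided power envelope of $W(k_L)[t]\to\co_L$, $t\mapsto\varpi$, with log structure given by $t$ and with $\phi(t)=t^p$. Give $Z$ its canonical log structure $M_Z$, and $Z_1=Z\otimes\bz/p$ the induced one. Let $H$ be the $i$-th Hyodo--Kato cohomology of $Z$, and put
\[ H_{\mathcal S}=\bigl(\varprojlim_r H^i_{\text{log-crys}}(Z_1/(\mathcal S/p^r))\bigr)\otimes\bq. \]
We use three known facts.
\begin{enumerate}
\item There is an $L_0$-linear, $\phi$-equivariant map $\iota:H\to H_{\mathcal S}$ whose composite $\rho$ with the base change map $H_{\mathcal S}\to H^i_{dR}(Z_\eta/L)$ induces the Hyodo--Kato isomorphism (\cite[\S5]{hk}, \cite[\S4.4]{tsuji}).
\item With the Hodge filtration transported by $\rho$, the $(\phi,N)$-module $H$ is weakly admissible \cite[Thm.~0.2]{tsuji}.
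\item $H^{[0,1)}$ is killed by $N$ and is isomorphic to $H^i(Z_s,W\co_{Z_s})_\bq$ \cite[Lemma 3.1]{wu}.
\end{enumerate}

We first construct a map $\mathrm{ev}:H_{\mathcal S}\to M^i(Z)$. The sheaf $W_m\co_Z$ has no $p$-torsion. The kernel of $W_m\co_Z\to\co_{Z_1}$ is generated by $p$ and the image of $V$, and it is stable under divided powers since $(Vx)^n=p^{n-1}V(x^n)$. Thus $T_{m,r}=(|Z_1|,W_m\co_Z/p^r)$ is a divided power thickening of $Z_1$. We give it the log structure associated with $M_Z\to W_m\co_Z$, $b\mapsto[b]$, so that $Z_1\to T_{m,r}$ is exact.

Consider the map $W(k_L)[t]\to W_m(\co_L)$ which sends $t$ to $[\varpi]$ and $b\in W(k_L)$ to the vector with ghost components $(b,\phi b,\phi^2b,\dots)$. It lifts $t\mapsto\varpi$, so it extends to $\mathcal S$, and it intertwines $\phi$ and $F$. This makes $T_{m,r}$ an object of the log crystalline site of $Z_1$ over $\mathcal S/p^r$. Evaluation on it gives maps
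\[ H^i_{\text{log-crys}}(Z_1/(\mathcal S/p^r))\to H^i(Z,W_m\co_Z/p^r). \]
By finite generation, the limit of the targets over $r$ is $H^i(Z,W_m\co_Z)$. The limit over $r$ and $m$ defines $\mathrm{ev}$.

The map $F$, together with the $p$-th power on $M_Z$, defines a divided power morphism $T_{m,r}\to T_{m+1,r}$ compatible with the Frobenius maps of $Z_1$ and $\mathcal S$. Hence $\mathrm{ev}\circ\phi=F\circ\mathrm{ev}$. Since $T_{1,r}=Z\otimes\bz/p^r$, the map $w_0\circ\mathrm{ev}$ is the composite $H_{\mathcal S}\to H^i_{dR}(Z_\eta/L)\to H^i(Z_\eta,\co)$.

It follows that $\mathrm{ev}\circ\iota$ restricts to a $\bq_p$-linear map $\beta:H^{[0,1)}\to M^i(Z)^{[0,1)}$, and that
\[ \ker(w\beta)=D:=\{h\in H^{[0,1)}:\rho(\phi^jh)\in Fil^1\text{ for all }j\ge0\}. \]
This is an $L_0$-subspace, stable under $\phi$ and, by (3), under $N$. Its Hodge number is at least $\dim D$. If $D\neq0$, its Newton number is less than $\dim D$, contradicting (2). So $w\beta$ is injective. By (3) and Lemma \ref{lift}, the source and target of $\beta$ have the same finite dimension over $\bq_p$. Therefore $\beta$ is bijective, and $w$ is injective on its target.
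\end{proof}

\subsection{General case} Let $X$ be a model. By \cite[Thm.~6.5]{dj}, each irreducible component of $X$ has an alteration which is an integral, projective semistable model. Let $f:X^{(1)}\to X$ be their disjoint union. In the same way, choose a semistable alteration $X^{(2)}$ of the closure of the generic fibre in $X^{(1)}\times_XX^{(1)}$, with projections $q_1,q_2:X^{(2)}\to X^{(1)}$. By \cite[Prop.~3.2]{wu} the sequence
\begin{equation}\label{descent}
0\to H^i(X_{\bar\eta},\bq_p)\xrightarrow{f^*}H^i(X^{(1)}_{\bar\eta},\bq_p)\xrightarrow{q_1^*-q_2^*}H^i(X^{(2)}_{\bar\eta},\bq_p)
\end{equation}
is exact. The functors $D_{crys}$ and $(-\otimes\mathbb C_p)^G$ are left exact. By the Hodge--Tate decomposition \cite{faltings}, the second takes $H^i(X_{\bar\eta},\bq_p)$ functorially to $H^i(X_\eta,\co)$. Hence the analogues of (\ref{descent}) for $\mathcal D^i$ and $\Gh^i$ are exact.

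For $v\in\mathcal D^i(X)$, Theorem \ref{wuthm} gives a unique $\tilde v\in M^i(X^{(1)})^{[0,1)}$ with $\speci'(\tilde v)=f^*v$.

\begin{prop}\label{ghost}
There is a unique map $\gamma:\mathcal D^i(X)\to\Gh^i(X)$ with $f^*\gamma(v)=w(\tilde v)$ for all $v$. It is injective, and $\gamma\circ\speci'=w$ on $M^i(X)^{[0,1)}$.
\end{prop}

\begin{proof}
The classes $q_1^*\tilde v$ and $q_2^*\tilde v$ have the same image under $\speci'$. They are therefore equal, by Theorem \ref{wuthm} for $X^{(2)}$. So $q_1^*w(\tilde v)=q_2^*w(\tilde v)$, and $w(\tilde v)$ comes from a unique element of $\Gh^i(X)$. This defines an additive map $\gamma$.

If $\gamma(v)=0$, then $\tilde v=0$ by Lemma \ref{faithful}. Hence $f^*v=0$ and $v=0$. If $v=\speci'(x)$, then $\tilde v=f^*x$, and so $\gamma(v)=w(x)$.
\end{proof}

\section{\bf Construction of the trace map}\label{tracesect}

In this section all schemes, apart from absolute integral closures, are of finite type over $R$ or over a localization of a finitely generated $R$-algebra. They are integral and flat over $R$. A {\em modification} is a proper birational morphism. For a scheme $Y$ over a local ring $(A,\fm)$, we write $H^j_\fm(Y,-)$ for cohomology with supports in the closed fibre, and we omit $Y$ when $Y=\Spec(A)$.

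We call a construction {\em natural in $W_m$} if it is functorial for all additive natural transformations $W_m\to W_{m'}$ of functors on $\bz_p$-algebras. These include restriction, $F$, the ghost components $w_j:W_m\to W_1$, and multiplication by elements of $\bz_p$.

\subsection{A local condition}

\begin{defi}
Let $N\geq1$ be an integer. A normal local domain $(A,\fm)$ of dimension $a$ satisfies $(\mathrm W_N)$ if, for every $m$, multiplication by $N$ kills
\begin{enumerate}
\item[(i)] the groups $H^j_\fm(W_m\co)$ for $j<a$, and
\item[(ii)] the kernel of $H^a_\fm(W_m\co)\to H^a_\fm(Y,W_m\co)$, for every modification $Y\to\Spec(A)$.
\end{enumerate}
A normal scheme satisfies $(\mathrm W_N)$ if all its local rings do.
\end{defi}

For $N=1$, the case $m=1$ of this condition is pseudo-rationality \cite{lt}. If $A$ is Cohen--Macaulay, the groups in (i) vanish by (\ref{dev}).

\begin{lemma}\label{retract}
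Let $U$ be a normal scheme of dimension $d$ satisfying $(\mathrm W_N)$. Let $g:Y\to U$ be a modification, $T\subseteq U$ a closed subset, and $i\geq0$. There are abelian groups $Q_m$ and maps
\[ \epsilon_m:H^i_{g^{-1}T}(Y,W_m\co)\to Q_m, \]
natural in $W_m$, such that $N^{d+1}$ kills the kernel and cokernel of
\[ \epsilon_m g^*:H^i_T(U,W_m\co)\to Q_m. \]
In particular $g^*$ is injective on $H^i_T(U,W_m\co)$ if $N=1$.
\end{lemma}

\begin{proof}
Put $\mathcal K=Rg_*W_m\co_Y$. As $U$ is normal, $\mathcal H^0(\mathcal K)=W_m\co_U$. Let $x\in U$ be a point with $\dim\co_{U,x}=a$. We claim that
\begin{equation}\label{top}
H^j_x(\mathcal K)=0\text{ for }j>a,\qquad H^a_x(W_m\co_U)\to H^a_x(\mathcal K)\text{ is surjective}.
\end{equation}
The fibre of $g$ over a point of codimension $e\ge1$ has dimension at most $e-1$. So for $q\geq1$ the support of $R^qg_*\co_Y$ in $\Spec(\co_{U,x})$ is a closed subset of dimension at most $a-q-1$. By (\ref{dev}) this subset contains the support of $\mathcal H^q(\mathcal K)$. Grothendieck's vanishing theorem for abelian sheaves now gives $H^j_x(\tau_{\ge1}\mathcal K)=0$ for $j\ge a$, and also $H^j_x(W_m\co_U)=0$ for $j>a$. This proves (\ref{top}).

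For $\mathcal F=W_m\co_U$ or $\mathcal F=\mathcal K$, consider the coniveau spectral sequence \cite[Ch.~IV]{rd}
\[ E_1^{a,b}(\mathcal F)=\bigoplus_{x\in T,\ \dim\co_{U,x}=a}H^{a+b}_x(\mathcal F)\Rightarrow H^{a+b}_T(U,\mathcal F). \]
In both cases $E_1^{a,b}=0$ unless $0\le a\le d$ and $b\le0$. The row $b=0$ thus receives no differential $d_r$ with $r\geq2$, and there is an edge map
\[ H^i_T(U,\mathcal F)\twoheadrightarrow E_\infty^{i,0}(\mathcal F)\hookrightarrow E_2^{i,0}(\mathcal F). \]
Let $Q_m=E_2^{i,0}(\mathcal K)$, and let $\epsilon_m$ be the edge map of $\mathcal K$. Then $\epsilon_mg^*$ is the composite
\[ H^i_T(U,W_m\co)\to E_2^{i,0}(W_m\co_U)\to E_2^{i,0}(\mathcal K). \]
By (i), the rows $b<0$ for $W_m\co_U$ are killed by $N$. Hence $N^d$ kills the kernel and cokernel of the first arrow. By (\ref{top}) and (ii), the map of complexes $E_1^{\bullet,0}(W_m\co_U)\to E_1^{\bullet,0}(\mathcal K)$ is surjective, with kernel killed by $N$. Hence $N$ kills the kernel and cokernel of the second arrow.
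\end{proof}

\begin{prop}\label{trace}
Let $U$ be normal, of finite type over $S$, and satisfy $(\mathrm W_N)$ for some $N$. Let $f:U'\to U$ be proper, surjective and generically finite. Then there are a $\bq_p[F]$-linear map $\tau$ and an additive map $\tau_\eta$,
\[ \tau:M^i(U')\to M^i(U),\qquad\tau_\eta:\Gh^i(U')\to\Gh^i(U), \]
such that $\tau f^*=1$, $\tau_\eta f^*=1$ and $w\tau=\tau_\eta w$.
\end{prop}

\begin{proof}
By flattening \cite[I, 5.2.2]{rg} and normalization, there is a modification $g:Y\to U$, with $Y$ normal, such that the strict transform $h:Y'\to Y$ of $f$ is finite. Let $g':Y'\to U'$ be the projection. For a section $b$ of $h_*W_m\co_{Y'}$ put
\begin{equation}\label{fintrace}
\trace(b)=\sum_\sigma W_m(\sigma)(b),
\end{equation}
where $\sigma$ runs through the $K(Y)$-embeddings of $K(Y')$ into an algebraic closure. The Witt coordinates of this sum are Galois invariant and integral over $\co_Y$, so they lie in $\co_Y$. We get a map $\trace:h_*W_m\co_{Y'}\to W_m\co_Y$, natural in $W_m$, with $\trace\circ h^*=\deg f$. It induces a map on cohomology, since $R^qh_*W_m\co_{Y'}=0$ for $q>0$.

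Apply Lemma \ref{retract} with $T=U$, and put $\theta_m=\epsilon_mg^*$ and $N'=N^{d+1}$. For $y\in Q_m$ choose $x$ with $\theta_m(x)=N'y$, and set $\psi_m(y)=N'x$. This is independent of $x$. So $\psi_m$ is a homomorphism, natural in $W_m$, with $\psi_m\theta_m=N'^2$. The maps
\[ \tau_m=\psi_m\circ\epsilon_m\circ\trace\circ g'^*:H^i(U',W_m\co)\to H^i(U,W_m\co) \]
are natural in $W_m$, and $\tau_mf^*=N'^2\deg f$. Let $\tau$ be induced by $\varprojlim\tau_m$, and let $\tau_\eta$ be induced by $\tau_1$ on each factor, both divided by $N'^2\deg f$. Naturality gives the linearity of $\tau$ and the identity $w\tau=\tau_\eta w$.
\end{proof}

\subsection{Singularities of rational type} We now verify $(\mathrm W_N)$. Let $(A,\fm)$ be a normal local domain of dimension $a$.

\begin{lemma}\label{five}
Let $Z$ be an $A$-scheme, not necessarily noetherian. Suppose that $H^{a-1}_\fm(Z,\co)=0$ and that $H^a_\fm(A)\to H^a_\fm(Z,\co)$ is injective. Then $H^a_\fm(W_m\co)\to H^a_\fm(Z,W_m\co)$ is injective for all $m$.
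\end{lemma}

\begin{proof}
By (\ref{dev}) we have $H^{a-1}_\fm(Z,W_m\co)=0$, so $V^m$ is injective on $H^a_\fm(Z,\co)$. Let $\xi\in H^a_\fm(W_{m+1}\co)$ vanish on $Z$. By induction its image in $H^a_\fm(W_m\co)$ is zero, so $\xi=V^m\xi'$ with $\xi'\in H^a_\fm(A)$. Then $\xi'$ vanishes on $Z$, and hence $\xi'=0$.
\end{proof}

\begin{lemma}\label{ab}
If $A$ is Cohen--Macaulay and satisfies (a) or (b), then it satisfies $(\mathrm W_1)$. In particular, so does every regular local ring.
\end{lemma}

\begin{proof}
Only (ii) needs proof. Let $Y\to\Spec(A)$ be a modification.

Assume (a), and let $Y^+$ be the normalization of $Y$ in the fraction field of $A^+$. We use two theorems of Bhatt, valid for excellent normal local domains with $p\in\fm$:
\[ A^+/p\simeq R\Gamma(Y^+,\co/p),\qquad H^j_\fm(A^+)=0\text{ for }j<a. \]
The first is \cite[Thm.~3.1]{bhatt}, after passing to the limit over the finite covers of $Y$. The second is \cite[Thm.~5.1]{bhatt}. By the first, $p$ is invertible on the cone of $A^+\to R\Gamma(Y^+,\co)$, so this cone is killed by $R\Gamma_\fm$. Thus $H^j_\fm(Y^+,\co)=H^j_\fm(A^+)$ for all $j$, and Lemma \ref{five} applies to $Z=Y^+$. Since $Y^+\to\Spec(A)$ factors through $Y$, this proves (ii).

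Next let $A$ be regular. If $p\in\fm$, then (a) holds by the direct summand theorem \cite{andre}. If $p\notin\fm$, the ghost components give $W_m\co\simeq\co^m$, and (ii) holds because regular local rings are pseudo-rational \cite[\S4]{lt}.

Finally assume (b). By Grothendieck duality and local duality, $H^j_\fm(\tilde V,\co)$ is the Matlis dual of $H^{a-j}(\tilde V,\omega_{\tilde V})$. So Lemma \ref{five} applies to $Z=\tilde V$. Replacing $Y$ by a further modification, we may assume that it dominates $\tilde V$. We have just seen that the regular scheme $\tilde V$ satisfies $(\mathrm W_1)$. By Lemma \ref{retract}, with $T$ the closed fibre, $H^a_\fm(\tilde V,W_m\co)\to H^a_\fm(Y,W_m\co)$ is injective. This proves (ii).
\end{proof}

\begin{prop}\label{local}
Let $U$ be a connected open subscheme of rational type in a model. Then $U$ satisfies $(\mathrm W_N)$ for some $N$.
\end{prop}

\begin{proof}
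The local rings at points of $U_\eta$ are regular, so they satisfy $(\mathrm W_1)$. Choose finitely many $V'\to V$ as in Definition \ref{rattype} such that the $V$ cover $U$. Let $N$ be a common multiple of their degrees.

Let $y\in V$ be a point of characteristic $p$, and let $(B,\mathfrak n)$ be its local ring, of dimension $a$. By going down, the local rings of $V'$ at the points $y'$ above $y$ have dimension $a$. By Lemma \ref{ab} they satisfy $(\mathrm W_1)$. The trace (\ref{fintrace}) shows that $N$ kills the kernel of
\[ H^j_{\mathfrak n}(W_m\co)\to\bigoplus_{y'}H^j_{y'}(W_m\co_{V'}). \]
For $j<a$ the target is zero, which gives (i). For $j=a$, suppose that a class vanishes on a modification of $\Spec(B)$. Its image at $y'$ vanishes on the strict transform, a modification of $\Spec(\co_{V',y'})$, and is therefore zero. This gives (ii). So $B$ satisfies $(\mathrm W_N)$.

Let $(A,\fm)$ be the local ring of $U$ at the image of $y$. Modifications of $\Spec(A)$ pull back to modifications of $\Spec(B)$. It therefore suffices to show that $H^j_\fm(W_m\co)\to H^j_{\mathfrak n}(W_m\co)$ is injective. The functor $W_m$ preserves \'etale maps \cite[Thm.~2.4]{vdk} and localizations, so $W_m(A)\to W_m(B)$ is flat. Since $p\in\fm$, a Witt vector over $A$ or $B$ is a unit if and only if its first coordinate is. So this is a local map of local rings, and it is faithfully flat. Both local cohomology groups are computed by the \v Cech complex on $[t_1],\dots,[t_a]$, where $t_1,\dots,t_a$ is a system of parameters of $A$. The injectivity follows from faithful flatness.
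\end{proof}

\section{\bf Proof of the main theorem}\label{proofsect}

\begin{proof}[Proof of Theorem \ref{main}]
Put $U=X\setminus\Sigma$ and $c=c(X)$. Then $H^j_\Sigma(X,\co)=0$ for $j<c$, and by (\ref{dev}) the same holds for $W_m\co$. Hence the restriction map
\begin{equation}\label{res}
M^i(X)\to M^i(U)
\end{equation}
is injective for $i\le c-1$ and bijective for $i\le c-2$. Also $\Gh^i(U)=\Gh^i(X)$, because $U_\eta=X_\eta$.

Let $f:X^{(1)}\to X$ be as in section \ref{ghostsect}, and put $U'=f^{-1}(U)$. Over each connected component of $U$ lies exactly one component of $U'$. Propositions \ref{local} and \ref{trace}, applied to each component, give maps $\tau$ and $\tau_\eta$ for $U'\to U$.

Let $i\le c-1$, and let $x\in M^i(X)^{[0,1)}$ satisfy $\speci'(x)=0$. Then $f^*x=0$ by Theorem \ref{wuthm}. So $x|_U=\tau f^*(x|_U)=0$, and $x=0$ since (\ref{res}) is injective.

Let $i\le c-2$ and $v\in\mathcal D^i(X)$, and recall the class $\tilde v\in M^i(X^{(1)})^{[0,1)}$. Since $\tau$ is $\bq_p[F]$-linear, $\tau(\tilde v|_{U'})$ lies in $M^i(U)^{[0,1)}$. Since (\ref{res}) is an isomorphism of $\bq_p[F]$-modules, this class is the restriction of some $x\in M^i(X)^{[0,1)}$. By Propositions \ref{ghost} and \ref{trace},
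\[ \gamma(\speci'(x))=w(x)=\tau_\eta w(\tilde v)=\tau_\eta f^*\gamma(v)=\gamma(v). \]
As $\gamma$ is injective, $\speci'(x)=v$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) This is the slope $0$ part of the theorem, under the isomorphisms $\lambda_s$ and $\lambda_\eta$ of \cite[Prop.~1.1]{wu}.

(2) Write $|k'|=p^r$. By the trace formula in rigid cohomology (compare \cite[\S1]{bbe}) and the theorem,
\[ |X_s(k')|\equiv\sum_i(-1)^i\trace(\phi^r\mid\mathcal D^i(X))\pmod{p^r}, \]
where the traces are taken over $W(k)[1/p]$. The right side depends only on $X_\eta$. If $H^i(X_\eta,\co)=0$, then $\mathcal D^i(X)=0$ by Proposition \ref{ghost}. If $X_\eta$ is geometrically connected, the term $i=0$ equals $1$.

(3) For $i=0$ both sides have slope $0$. For $i=1$ the statement is known for the semistable models $X^{(1)}$ and $X^{(2)}$ (\cite{chia}; see \cite[\S1.2]{wu}). By (\ref{descent}) it is therefore enough to show that
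\begin{equation}\label{h1}
0\to H^1_{rig}(X_s/k)\to H^1_{rig}(X^{(1)}_s/k)\to H^1_{rig}(X^{(2)}_s/k)
\end{equation}
is exact. By the theorem, its slope $[0,1)$-part is exact.

Let $Y$ be a proper $k$-scheme and $Y_\bullet\to Y$ a proper hypercovering by smooth projective schemes. By cohomological descent \cite{tsuzuki}, $H^1_{rig}(Y/k)$ is the sum of a part of weight $0$, which has slope $0$, and a part of weight $1$. The latter is the kernel of $H^1_{rig}(Y_0/k)\to H^1_{rig}(Y_1/k)$, which is the rational Dieudonn\'e module of the cokernel of $\mathrm{Alb}(Y_1)\to\mathrm{Alb}(Y_0)$. Morphisms lift to suitable hypercoverings, and refining a hypercovering changes this abelian variety by an isogeny. So the weight $1$ part of (\ref{h1}) comes from a complex of abelian varieties up to isogeny, and its homology groups are Dieudonn\'e modules of abelian varieties. A nonzero abelian variety has a slope at most $1/2$. Hence these groups vanish at the first two terms of (\ref{h1}).
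\end{proof}

\begin{exam}\label{sharp}
Let $n\ge1$, $d=n+2$ and $p\equiv1\pmod d$. Define $X\subset\mathbb P^{n+1}_S$ by
\[ x_0^d+\dots+x_n^d+\pi^dx_{n+1}^d=0. \]
The special fibre is a cone, and $X$ is smooth over $S$ away from its vertex $x$. So $\Sigma\subseteq\{x\}$, and $\co_{X,x}$ has depth $n+1$. Blowing up $x$ resolves the singularity, with a smooth exceptional divisor of discrepancy $n+1-d=-1$. Thus $X$ is log canonical.

The scheme $X_s\setminus\{x\}$ is a line bundle over a smooth projective scheme, so its compactly supported rigid cohomology has slopes $\geq1$. Hence $H^n(X_s,W\co_{X_s})_\bq=0$.

On the other hand $X_\eta\simeq Z_\eta$, where $Z$ is the smooth Fermat hypersurface of degree $d$ over $S$. The Hasse invariant of $Z_s$ is
\[ (p-1)!\big/\bigl(\tfrac{p-1}{d}!\bigr)^d\not\equiv0\pmod p, \]
so its Artin--Mazur formal group has height one. Therefore $\mathcal D^n(X)\simeq H^n(Z_s,W\co_{Z_s})_\bq\ne0$. It follows that $c(X)=n+1$ and that (\ref{sp}) is not surjective for $i=c(X)-1$.
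\end{exam}

\begin{rem}\label{open}
We do not know whether (\ref{sp}) is bijective for every pseudo-rational model, or for every klt model. In the first case the difficulty is to pass from $m=1$ to all $m$ in $(\mathrm W_N)$: the proof of Lemma \ref{five} needs the vanishing of $H^{a-1}_\fm(Z,\co)$, which pseudo-rationality is not known to provide. In the second case condition (i) is also missing, since klt singularities of residue characteristic $p$ need not be Cohen--Macaulay. The proof of Theorem \ref{main} applies unchanged to any normal model for which $(\mathrm W_N)$ can be verified.

The restriction to slopes below $1$ is essential to Lemmas \ref{lift} and \ref{faithful}. In slope $1$ the map $\speci'$ is not injective in general, as $H^2$ of a semistable curve with reducible special fibre shows. Its surjectivity in all slopes for regular $X$, predicted by \cite[Conj.~1.2]{wu}, is not settled here.
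\end{rem}

\end{document}
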